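\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newenvironment{proof}{\medskip\noindent{\bf Proof:}\hspace{1mm}}{\hfill$\Box$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Exponential bounds in structural Ramsey theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A theorem of Ne\v{s}et\v{r}il and R\"odl and of Abramson and Harrington extends Ramsey's theorem from complete graphs to ordered relational structures. We determine its growth rate for colorings of pairs in any fixed binary language, showing that a structure on $n$ points has a Ramsey host on $2^{O(n)}$ points.

In particular, for every ordered graph $H$ on $n$ vertices there is an ordered graph on $2^{O(n)}$ vertices with the following property. However its edges and non-edges are colored with a fixed number of colors, it contains an induced, order-preserving copy of $H$ whose edges all have one color and whose non-edges all have one color. For every $H$, this is tight up to the constant in the exponent. The case where the order is ignored and only edges are colored is a conjecture of Erd\H{o}s, recently proved by Arag\~ao, Campos, Dahia, Filipe and Marciano.

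The proof is short and works in every uniformity. It shows that the ordered induced Ramsey number of a $k$-uniform hypergraph on $n$ vertices is at most a power, depending only on $k$, of the ordinary Ramsey number of the clique on $2n$ vertices.
\end{abstract}

\section{Introduction}

Write $r_k(n;q)$ for the least $N$ such that every $q$-coloring of the $k$-subsets of an $N$-element set is constant on the $k$-subsets of some $n$-element set. Ramsey \cite{R30} proved that these numbers are finite. For graphs they grow exponentially in $n$: Erd\H{o}s \cite{E47} showed that $r_2(n;2)\geq 2^{n/2}$ for $n\geq 2$, and the argument of Erd\H{o}s and Szekeres \cite{ES35} gives
\begin{equation}\label{es}
r_2(n;q)\leq q^{qn}\qquad\mbox{for all } q\geq 2.
\end{equation}

Structural Ramsey theory replaces the clique by an arbitrary finite structure, which must be found inside a suitable host with all of its relations and non-relations intact. The basic existence theorems date from the 1970s, but their original proofs produce enormous hosts. One would like to know whether a general structure really needs a much larger host than a clique of the same size. We show in two settings that it does not.

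\subsection{Ramsey's theorem for ordered binary structures}

The induced Ramsey number $r_{\rm ind}(H;q)$ of a graph $H$ is the least order of a graph in which every $q$-coloring of the edges yields a monochromatic induced copy of $H$. Its existence was proved by Deuber \cite{D75}, by Erd\H{o}s, Hajnal and P\'osa \cite{EHP75} and by R\"odl \cite{R73}. Erd\H{o}s conjectured that $r_{\rm ind}(H;2)\leq 2^{O(n)}$ for all $H$ on $n$ vertices. Kohayakawa, Pr\"omel and R\"odl \cite{KPR98} obtained the bound $2^{O(n\log^2n)}$, which Conlon, Fox and Sudakov \cite{CFS12} lowered to $2^{O(n\log n)}$. In 2025, Arag\~ao, Campos, Dahia, Filipe and Marciano \cite{ACDFM} proved the conjecture. Using hypergraph containers in a random host, they showed that $r_{\rm ind}(H;q)\leq q^{O(qn)}$.

The induced Ramsey theorem is the first case of a general theorem of Ne\v{s}et\v{r}il and R\"odl \cite{NR77} and Abramson and Harrington \cite{AH78}. For pairs, this theorem may be phrased as follows. An {\it $\ell$-structure} is a finite linearly ordered set in which each pair carries a {\it label} from $[\ell]=\{1,\ldots,\ell\}$. A {\it copy} of one $\ell$-structure in another is the image of an injection that preserves order and labels. When the pairs of the host are colored, we call a copy {\it homogeneous} if any two of its pairs with the same label have the same color. The theorem says that for every $\ell$-structure $B$ and every $q$ there is an $\ell$-structure in which each $q$-coloring of the pairs yields a homogeneous copy of $B$. Let $s(B;q)$ be the least order of such a host. Structures in any finite language of unary and binary relations reduce to this setting, as we explain in Section \ref{languages}.

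For $q\geq 2$, the function $s(B;q)$ is always at least exponential. Suppose that $B$ has $n$ vertices, and $2$-color the pairs of a host of order $N$ at random. There are at most $N^n$ copies of $B$, each homogeneous with probability at most $2^{\ell-\binom n2}$. Therefore,
\begin{equation}\label{lower}
s(B;q)\geq 2^{(n-1)/2-\ell/n}.
\end{equation}

Even for $\ell=2$, where $B$ is an ordered graph, a homogeneous copy is more than the induced Ramsey theorem provides, since the order is prescribed and the non-edges are colored too. Each demand can be met using \cite{ACDFM}, but at a price. The order can be forced by first passing to a polynomially larger graph, as in the work of R\"odl and Winkler \cite{RW89}, which leads to a bound of the form $2^{n^{O(1)}}$. The non-edges can be handled by applying the theorem again to the complement of the host, which costs a second exponential. To our knowledge, no bound of the form $2^{O(n)}$ was known under either demand. We prove such a bound for every fixed number of labels, which settles the analogue of Erd\H{o}s' conjecture for all ordered binary structures.

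\begin{theorem}\label{binary}
Let $\ell,q,n\geq 2$ and $Q=q^{\ell}$. Every $\ell$-structure $B$ on $n$ vertices satisfies
$$s(B;q)\leq Q^{84Qn}.$$
Hence, by (\ref{lower}), $s(B;q)=2^{\Theta(n)}$ for fixed $\ell$ and $q$.
\end{theorem}

A single random host works for all $B$ at once, and the color that each label receives does not depend on $B$. The exponential dependence of the constant on $\ell$ is unavoidable (see Proposition \ref{labels}).

\subsection{Induced Ramsey numbers of ordered hypergraphs}

For an ordered $k$-uniform hypergraph $H$, let $r^<_{\rm ind}(H;q)$ be the least order of an ordered $k$-uniform hypergraph in which every $q$-coloring of the edges yields a monochromatic, induced, order-preserving copy of $H$. This is at least the usual induced Ramsey number of the underlying hypergraph.

When $k\geq 3$, it is natural to measure induced Ramsey numbers against ordinary ones. Conlon, Dellamonica, La Fleur, R\"odl and Schacht \cite{CDLRS} used containers to prove such a comparison in the unordered case. In their bound, the ordinary Ramsey number of $H$ is raised to a power that grows polynomially with the size of $H$. If we compare instead with a clique on twice as many vertices, then the power need only depend on the uniformity.

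\begin{theorem}\label{hyper}
Let $n\geq k\geq 2$ and $q\geq 2$. Every ordered $k$-uniform hypergraph $H$ on $n$ vertices satisfies
$$r^<_{\rm ind}(H;q)\leq r_k(2n;q)^{21k^2}.$$
\end{theorem}

By (\ref{es}), the case $k=2$ contains the theorem of \cite{ACDFM}, which we do not use.

Both results follow from one theorem about random hosts, whose proof has two ingredients. The first converts a coloring of the host into a coloring by vectors, with one coordinate for each label, in such a way that the labels are quasirandom within every color class. We prove this by duality, following the proofs of the dense model theorem by Gowers \cite{G10} and by Reingold, Trevisan, Tulsiani and Vadhan \cite{RTTV}. The use of such duality to transfer Ramsey theorems to random hosts is due to Conlon and Gowers \cite{CG16}. Ramsey's theorem then supplies many monochromatic cliques in the vector coloring. Supersaturation of this kind is also the starting point in \cite{CDLRS} and in the recent work of Dragani\'c and Sudakov \cite{DS26}.

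For graphs, these cliques may have density as low as $2^{-\Theta(n^2)}$, so the usual counting lemma would require a host of order $2^{\Theta(n^2)}$. The second ingredient is a counting lemma that only requires the error to be small compared with the cost of adding a {\it single} vertex to a clique. This is what makes the exponent linear.

{\bf Organization of the paper.} The counting lemma is in Section \ref{sectcount} and the vector coloring is constructed in Section \ref{sectdecouple}. We combine them in Section \ref{sectmain} to prove Theorems \ref{binary} and \ref{hyper}. Section \ref{sectremarks} treats general binary languages, the dependence on the number of labels and some limitations of the method. Unless another distribution is specified, $\E$ denotes the uniform average, and an empty product equals $1$.

\section{Counting large cliques}\label{sectcount}

Let $X=V_1\times\cdots\times V_k$ be a product of nonempty finite sets. A {\it cylinder intersection} in $X$ is a set $K=K_1\cap\cdots\cap K_k$, where membership in $K_i\subseteq X$ does not depend on the $i$th coordinate. For $k=2$, these are the sets $A\times B$. The {\it cut norm} of $h:X\to\mathbb{R}$ is
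$$\|h\|_{\Box}=\max_K\left|\E_{x\in X}\,h(x)\one_K(x)\right|,$$
the maximum being over all cylinder intersections. If $u_1,\ldots,u_k:X\to[0,1]$ and each $u_i$ does not depend on the $i$th coordinate, then writing $u_i=\int_0^1\one_{\{u_i>\theta\}}\,d\theta$ shows that
\begin{equation}\label{cut}
\left|\E\, hu_1\cdots u_k\right|\leq\|h\|_{\Box}.
\end{equation}

The standard counting lemma for the cut norm (see, for example, \cite{LS06}) replaces one factor of a product at a time. We do the same, but bound each error by the density of a smaller clique, and then control all of these densities simultaneously. Given nonempty finite sets $V_i$ and a set $e$ of indices, we write $V_e=\prod_{i\in e}V_i$ and $x_e=(x_i)_{i\in e}$.

\begin{lemma}\label{count}
Let $P$ be a set of size $p\geq k\geq 2$, let $d=\binom{p-1}{k-1}$, and suppose that $\beta,L\geq 1$ and $\delta>0$ satisfy
$$\binom pk\,\delta\,(\beta L^d)^k\leq\frac13.$$
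For each $e\in\binom Pk$, let $f_e,g_e:V_e\to[0,L]$ satisfy $\|f_e-g_e\|_{\Box}\leq\delta$. For $S\subseteq P$, put $t(S)=\E\prod_{e\in\binom Sk}f_e(x_e)$, and assume that
\begin{equation}\label{balanced}
t(S)\leq\beta^{|P\setminus S|}\,t(P)\qquad\mbox{for all }S\subseteq P.
\end{equation}
Then $\E\prod_{e\in\binom Pk}g_e(x_e)\geq t(P)/2>0$.
\end{lemma}

\begin{proof}
Taking $S=\emptyset$ in (\ref{balanced}) shows that $t(P)>0$. For $F\subseteq\binom Pk$ and $S\subseteq P$, define
$$t_F(S)=\E\prod_{e\in\binom Sk\cap F}g_e(x_e)\prod_{e\in\binom Sk\setminus F}f_e(x_e).$$
We first claim that if $e\in\binom Sk\setminus F$, then
\begin{equation}\label{switch}
\left|t_{F\cup\{e\}}(S)-t_F(S)\right|\leq\delta L^{kd}\,t_F(S\setminus e).
\end{equation}
The difference on the left is the average of $g_e-f_e$ times the factors indexed by the other $k$-sets $e'\subseteq S$. Fix the variables $x_i$ with $i\in S\setminus e$. At most $kd$ of the sets $e'$ meet $e$. Each of the corresponding factors takes values in $[0,L]$ and omits at least one of the variables indexed by $e$. Their product therefore has the form $L^{kd}u_1\cdots u_k$, with the $u_i$ as in (\ref{cut}). After multiplying by $g_e-f_e$ and averaging over $x_e$, we obtain a number of absolute value at most $\delta L^{kd}$. The factors with $e'\cap e=\emptyset$ are nonnegative and their product has average $t_F(S\setminus e)$. This proves (\ref{switch}).

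Now let
$$A=\max_{F,S}\ \beta^{-|P\setminus S|}\,t_F(S).$$
Given $F$ and $S$, start from the empty family and add the members of $F\cap\binom Sk$ one by one. By (\ref{switch}) and the definition of $A$,
\begin{equation}\label{total}
\left|t_F(S)-t(S)\right|\leq\binom pk\,\delta L^{kd}\beta^{|P\setminus S|+k}A\leq\frac13\,\beta^{|P\setminus S|}A.
\end{equation}
Apply this to a pair $(F,S)$ attaining the maximum. With (\ref{balanced}), it gives $A\leq t(P)+A/3$, so $A\leq 3t(P)/2$. The lemma now follows from (\ref{total}) with $S=P$ and $F=\binom Pk$.
\end{proof}

\section{Decoupling colors from labels}\label{sectdecouple}

To treat both theorems together, we give each label its own palette. Fix positive integers $q_1,\ldots,q_\ell$, and let
$$\Omega=[q_1]\times\cdots\times[q_\ell],\qquad Q=|\Omega|.$$
If $\gamma$ assigns a label in $[\ell]$ to each element of a set, then a {\it coloring} of that set is a function $\chi$ with $\chi(x)\in[q_{\gamma(x)}]$ for all $x$. Taking $q_a=1$ amounts to leaving label $a$ uncolored.

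We would like to give each $x$ a vector $\omega\in\Omega$, thinking of $\omega_a$ as the color that $x$ would have received had its label been $a$. The coordinate $\omega_{\gamma(x)}$ must be the true color, while the others are ours to choose. The next lemma says that if the labels are random, then we can choose a probability distribution on such vectors for each $x$ so that, as far as the cut norm can tell, vectors and labels are independent.

We will use two standard facts. The first is von Neumann's minimax theorem: a bilinear function on a product of two nonempty polytopes has equal min-max and max-min values. The second is Hoeffding's inequality \cite{H63}: the average of $J$ independent random variables with values in $[-1,1]$ and nonpositive means exceeds $\theta>0$ with probability at most $e^{-\theta^2J/2}$.

\begin{lemma}\label{decouple}
Let $k\geq 2$, $0<\epsilon\leq 1$ and $m\geq\max(2Q\ell,\,100k\epsilon^{-4})$. Let $X$ be a product of $k$ sets of size $m$ and choose $\gamma:X\to[\ell]$ uniformly at random. With probability at least $1-e^{-m}$, the following holds. For every coloring $\chi$ of $X$, there are functions $f_\omega:X\to[0,1]$, one for each $\omega\in\Omega$, such that
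\begin{itemize}
\item[(i)] $\sum_{\omega}f_\omega(x)=1$ for all $x\in X$;
\item[(ii)] $f_\omega(x)=0$ whenever $\omega_{\gamma(x)}\neq\chi(x)$;
\item[(iii)] $\|f_\omega\cdot(\one_{\{\gamma=a\}}-1/\ell)\|_{\Box}\leq\epsilon$ for all $\omega\in\Omega$ and $a\in[\ell]$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a function $v:X\times\Omega\times[\ell]\to[-1,1]$ a {\it test} if
$$v(x,\omega,a)=\pm\one_K(x)\,\one_{\{\omega=\omega'\}}\left(\one_{\{a=a'\}}-1/\ell\right)$$
for some choice of sign, cylinder intersection $K$, vector $\omega'\in\Omega$ and label $a'\in[\ell]$. Every test satisfies
\begin{equation}\label{test}
\sum_{a}v(x,\omega,a)=0\quad\mbox{for all }x,\omega,\qquad\quad\sum_{\omega}v(x,\omega,a)^2\leq 1\quad\mbox{for all }x,a.
\end{equation}
Since $m\geq 2Q\ell$, the number of tests is at most $2Q\ell\cdot 2^{km^{k-1}}\leq e^{2km^{k-1}}$. Let $M=\lceil 4\epsilon^{-2}\rceil\leq 5\epsilon^{-2}$ and let $\mathcal W$ be the set of averages of $M$ tests, with repetition allowed. This set does not depend on $\gamma$, and
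$$|\mathcal W|\leq\exp\left(10k\epsilon^{-2}m^{k-1}\right).$$

For $w\in\mathcal W$, define
$$\psi_w(x,a)=\max_{c\in[q_a]}\ \min_{\omega:\,\omega_a=c}w(x,\omega,a).$$
The key point is that $\sum_a\psi_w(x,a)\leq 0$ for every $x$. To see this, choose for each $a$ a color $c_a$ attaining the maximum, and put $\omega^*=(c_1,\ldots,c_\ell)$. Then $\psi_w(x,a)\leq w(x,\omega^*,a)$ for all $a$, and the right-hand sides sum to zero by (\ref{test}).

Thus, for fixed $w$, the $m^k$ random variables $\psi_w(x,\gamma(x))$ are independent, lie in $[-1,1]$ and have nonpositive means. By Hoeffding's inequality and the union bound, the statement
\begin{equation}\label{good}
\E_x\,\psi_w(x,\gamma(x))\leq\epsilon/2\qquad\mbox{for all }w\in\mathcal W
\end{equation}
fails with probability at most
$$\exp\left(10k\epsilon^{-2}m^{k-1}-\epsilon^2m^k/8\right)\leq e^{-m},$$
where we used $m\geq 100k\epsilon^{-4}$. We show that every $\gamma$ satisfying (\ref{good}) has the required property.

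Fix such a $\gamma$ and a coloring $\chi$. The families $f=(f_\omega)$ of nonnegative functions satisfying (i) and (ii) form a nonempty polytope $\mathcal F$. For $f\in\mathcal F$ and a function $v$ on $X\times\Omega\times[\ell]$, write
$$\langle f,v\rangle=\E_x\sum_\omega f_\omega(x)\,v(x,\omega,\gamma(x)),\qquad\|v\|^2=\E_x\sum_\omega v(x,\omega,\gamma(x))^2.$$
As $\sum_\omega f_\omega(x)^2\leq 1$, the Cauchy--Schwarz inequality gives $|\langle f,v\rangle|\leq\|v\|$. Condition (iii) says precisely that $\langle f,v\rangle\leq\epsilon$ for every test $v$.

Suppose that no $f\in\mathcal F$ satisfies (iii). By the minimax theorem, there is a convex combination $\bar v$ of tests with $\langle f,\bar v\rangle>\epsilon$ for all $f\in\mathcal F$. We approximate $\bar v$ using Maurey's sampling argument. Draw $M$ tests independently, with probabilities given by the coefficients of the combination, and let $w$ be their average. Each test has norm at most $1$ by (\ref{test}), so the expected value of $\|w-\bar v\|^2$ is at most $1/M\leq\epsilon^2/4$. Hence some $w\in\mathcal W$ has $\|w-\bar v\|\leq\epsilon/2$, and then $\langle f,w\rangle>\epsilon/2$ for all $f\in\mathcal F$.

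Finally, consider the $f\in\mathcal F$ which, at each $x$, puts all of its weight on a vector $\omega$ minimizing $w(x,\omega,\gamma(x))$ subject to $\omega_{\gamma(x)}=\chi(x)$. For this $f$,
$$\epsilon/2<\langle f,w\rangle\leq\E_x\,\psi_w(x,\gamma(x)),$$
contradicting (\ref{good}).
\end{proof}

\section{Homogeneous copies in random hosts}\label{sectmain}

A {\it $k$-uniform $\ell$-structure} is a finite linearly ordered set in which each $k$-subset carries a label from $[\ell]$. Copies are defined as before. We keep the notation $q_a$, $\Omega$ and $Q$ of the previous section.

\begin{theorem}\label{main}
Let $n\geq k\geq 2$ and $\ell,Q\geq 2$. Put
$$R=r_k(2n;Q),\qquad D=\binom{2n-1}{k-1},\qquad Z=R\,\ell^{D}.$$
Let $N\geq Z^{14k}$ and let $\Gamma$ be a uniformly random $k$-uniform $\ell$-structure on $[N]$. With probability at least $1-2^{-\sqrt N}$, the following holds. For every coloring of the $k$-sets of $\Gamma$ there is $\omega\in\Omega$ such that each $k$-uniform $\ell$-structure on $n$ vertices has a copy in $\Gamma$ in which, for all $a$, every $k$-set with label $a$ has color $\omega_a$.
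\end{theorem}

Here is the plan. We cut $[N]$ into $R$ intervals and apply Lemma \ref{decouple} to every $k$ of them. Ramsey's theorem gives a vector $\omega$ and $2n$ intervals spanning many cliques of color $\omega$. We then discard at most half of these intervals to arrange condition (\ref{balanced}). This is done by maximizing a weighted density, much as one passes to a spread subfamily in work on sunflowers \cite{ALWZ}. We have no control over which intervals survive, but this is harmless because the structure to be embedded has not yet entered the argument. Only in the last step do we use Lemma \ref{count} to impose its labels.

\begin{proof}
We begin with some simple estimates. Clearly, $R\geq 2n\geq 4$ and $D\geq 3$, so $Z\geq 32$. Also $R>Q$, because coloring each $k$-subset of $[Q]$ by its least element leaves no monochromatic set of size $k+1$, and $k+1\leq 2n$.

Let $\epsilon=Z^{-3k}$ and $m=\lfloor N/R\rfloor$. Then $m\geq\sqrt N$ and
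$$m\geq Z^{13k}\geq\max(2Q\ell,\,100k\epsilon^{-4}).$$
Choose disjoint intervals $V_1<\cdots<V_R$ in $[N]$, each of size $m$. For $e\in\binom{[R]}k$, identify $V_e$ with the family of $k$-sets having one vertex in each $V_i$ with $i\in e$. The labeling $\gamma$ of $\Gamma$ is uniformly random on $V_e$. Hence the conclusion of Lemma \ref{decouple} holds for all of the sets $V_e$, except with probability at most $R^ke^{-m}\leq me^{-m}\leq 2^{-\sqrt N}$. Assume from now on that it does.

Let $\chi$ be a coloring of $\Gamma$, and let $f_{e,\omega}:V_e\to[0,1]$ be the functions given by Lemma \ref{decouple}. Pick $x_i\in V_i$ uniformly and independently for $i\in[R]$. Then, independently for each $e\in\binom{[R]}k$, assign to $e$ a random vector, choosing $\omega$ with probability $f_{e,\omega}(x_e)$. This is possible by (i). By the definition of $R$, there is always a $2n$-subset of $[R]$ whose $k$-subsets all receive the same vector. We may therefore fix $\omega\in\Omega$ and $I\in\binom{[R]}{2n}$ such that all $k$-subsets of $I$ receive $\omega$ with probability at least $1/\big(Q\binom R{2n}\big)$. Writing $f_e=f_{e,\omega}$ and
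$$t(S)=\E\prod_{e\in\binom Sk}f_e(x_e)\qquad\mbox{for }S\subseteq I,$$
this probability is exactly $t(I)$. As $Q<R$, we have $t(I)\geq R^{-2n-1}$.

Let $\beta=R^2$ and choose $P\subseteq I$ to maximize $\beta^{|P|}t(P)$. By maximality, (\ref{balanced}) holds. Moreover, since $t(P)\leq 1$,
$$R^{2|P|}\geq\beta^{|P|}t(P)\geq\beta^{2n}t(I)\geq R^{2n-1}.$$
The integer $p=|P|$ therefore satisfies $n\leq p\leq 2n$.

Now let $B$ be any $k$-uniform $\ell$-structure on $n$ vertices. Identify its vertices, in order, with the first $n$ elements of $P$. For $e\in\binom Pk$, let $b(e)$ be the label of $e$ in $B$ if $e$ lies among these elements, and let $b(e)=1$ otherwise. Define $g_e:V_e\to[0,\ell]$ by
$$g_e=\ell\,f_e\,\one_{\{\gamma=b(e)\}}.$$
By (iii), $\|g_e-f_e\|_{\Box}\leq\ell\epsilon$. We apply Lemma \ref{count} with $L=\ell$ and $\delta=\ell\epsilon$. Its numerical hypothesis holds because $\binom{p-1}{k-1}\leq D$ and
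$$\binom pk\,\ell\epsilon\,(R^2\ell^D)^k\leq R^{3k}\ell^{kD+1}Z^{-3k}=\ell^{1-2kD}\leq\frac13.$$
We obtain vertices $x_i\in V_i$, for $i\in P$, with $g_e(x_e)>0$ for all $e\in\binom Pk$. Thus $x_e$ has label $b(e)$ and $f_{e,\omega}(x_e)>0$. By (ii), its color is $\omega_{b(e)}$. Since the $x_i$ increase with $i$, the first $n$ of them form the desired copy of $B$.
\end{proof}

The two theorems from the introduction now follow by choosing the palettes.

\medskip\noindent{\bf Proof of Theorem \ref{binary}:}\hspace{1mm}
Apply Theorem \ref{main} with $k=2$ and $q_1=\cdots=q_\ell=q$, so that $Q=q^\ell$ and $D=2n-1$. By (\ref{es}), $R\leq Q^{2Qn}$. Since $\ell\leq Q$, we also have $\ell^D\leq Q^{2n}\leq Q^{Qn}$. Hence $s(B;q)\leq Z^{28}\leq Q^{84Qn}$.\hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{hyper}:}\hspace{1mm}
Regard an ordered $k$-uniform hypergraph as a $k$-uniform $2$-structure, with label $1$ on edges and label $2$ on non-edges. Apply Theorem \ref{main} with $q_1=q$ and $q_2=1$, so that $R=r_k(2n;q)$. A random $2$-coloring of the $k$-subsets of $[R]$ always has a monochromatic $2n$-set, so $\binom R{2n}2^{1-\binom{2n}k}\geq 1$. Therefore,
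$$R^{2n}\geq 2^{\binom{2n}k}=2^{2nD/k},$$
that is, $2^D\leq R^k$. It follows that $Z\leq R^{k+1}$ and $r^<_{\rm ind}(H;q)\leq R^{14k(k+1)}\leq R^{21k^2}$.\hfill$\Box$

\section{Further remarks}\label{sectremarks}

\subsection{Arbitrary binary languages}\label{languages}

Theorem \ref{binary} makes no mention of unary relations or of relations that are not symmetric, but both are easily accommodated.

\begin{theorem}
For every finite language of unary and binary relations and every $q\geq 2$, there is a constant $C$ such that the following holds. For each ordered structure $B$ on $n\geq 2$ points in this language, there is an ordered structure on at most $2^{Cn}$ points such that, however its pairs are $q$-colored, it contains a copy of $B$ in which isomorphic two-point substructures have the same color.
\end{theorem}

\begin{proof}
Let $u$ be the number of isomorphism types of one-point structures. Give each pair $x<y$ of $B$ a label recording which binary relations hold for $(x,y)$ and which hold for $(y,x)$. This turns $B$ into an $\ell$-structure $B'$, where $\ell\geq 2$ depends only on the language. By Theorem \ref{binary}, $B'$ has a host $\Gamma$ for $q^{u^2}$ colors on a vertex set $[N]$ with $N\leq 2^{O(n)}$.

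Order $[N]\times[u]$ lexicographically and give the point $(x,i)$ the $i$th one-point type. For $x<y$, put between $(x,i)$ and $(y,j)$ the relations recorded by the label of $xy$ in $\Gamma$. Put no relations between distinct points with the same first coordinate. A $q$-coloring of the pairs of this structure induces a $q^{u^2}$-coloring of $\Gamma$, where $x<y$ receives the array of colors of the pairs $\{(x,i),(y,j)\}$. Take a homogeneous copy of $B'$, and replace each of its vertices $x$ by the point $(x,i)$ of the type that $B$ requires. In the resulting copy of $B$, the color of a pair is determined by its label and the types of its first and second points.
\end{proof}

For example, for fixed $q$ and every tournament $T$ on $n$ vertices, there is a tournament on $2^{O(n)}$ vertices in which each $q$-coloring of the arcs yields a copy of $T$ with at most two colors. If $T$ has a directed cycle then two colors are needed, as one sees by ordering the host and coloring each arc according to its direction.

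\subsection{The dependence on the number of labels}

The factor $Q=q^\ell$ in the exponent of Theorem \ref{binary} comes from applying Ramsey's theorem to a coloring by vectors. This may look wasteful. However, the following construction shows that if $s(B;q)\leq 2^{Cn}$ for all $n$ and all $\ell$-structures $B$ on $n$ vertices, then $C\geq q^\ell/(4\ell^2)$.

\begin{proposition}\label{labels}
For all $\ell,q\geq 2$, there is an $\ell$-structure $B$ on $4\ell^2$ vertices with $s(B;q)>2^{q^\ell}$.
\end{proposition}

\begin{proof}
By Walecki's classical construction, the edges of $K_{2\ell}$ can be partitioned into $\ell$ Hamilton paths. Using these as label classes, we get an $\ell$-structure $B_0$ in which every label crosses every nontrivial cut. Form $B$ by substituting a copy of $B_0$ for each vertex of $B_0$. In any partition of the vertices of $B$ into two parts, one part contains a copy of $B_0$. Indeed, either one of the substituted copies lies in the first part, or all of them meet the second.

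Consider a host with at most $2^{q^\ell}$ vertices. Assign to its vertices distinct binary strings whose positions are indexed by $[q]^\ell$, in some fixed order. If a pair has label $a$ and its two strings first differ in position $\omega$, give it color $\omega_a$.

Suppose that there is a homogeneous copy of $B$, with label $a$ in color $c_a$, and let $c=(c_1,\ldots,c_\ell)$. Splitting this copy according to the bit in position $c$, we find a copy $Y$ of $B_0$ on which that bit is constant. Let $\omega$ be the first position in which the strings of $Y$ do not all agree, so that $\omega\neq c$. Each label $a$ occurs on a pair of $Y$ whose strings first differ in position $\omega$. Hence $\omega_a=c_a$ for all $a$, a contradiction.
\end{proof}

\subsection{Explicit and restricted hosts}

Randomness was used only to obtain (\ref{good}). This condition asks that the labels be uncorrelated with certain nonlinear functions of many cylinder intersections, and we do not know how to deduce it from a bound on eigenvalues or discrepancy. It would be interesting to find explicit hosts of order $2^{O(n)}$ for Theorem \ref{binary}.

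Ne\v{s}et\v{r}il and R\"odl \cite{NR77} also proved a version of their theorem in which both $B$ and the host avoid a given family of irreducible structures, such as cliques. Our hosts contain every small structure, so the results of this paper do not address that version.

\end{document}
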